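\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand\labelenumi{(\roman{enumi})}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathfrak H}
\newcommand{\mc}{\mathcal}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\eu}{eu}

\title{The Iwaniec--Sarnak conjecture for Maass forms\\ over function fields with large constant field}
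\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Iwaniec and Sarnak conjectured that an $L^2$-normalized Hecke--Maass cusp form of eigenvalue $\lambda$ is $O(\lambda^\ep)$ on compact subsets of the modular surface. We prove the analogue over $\F_q(t)$ for every odd $q\ge 15^{1/\ep}$, and we obtain the exponent $1/8+O(1/\log q)$ on the whole surface.

The values of a Maass form are recovered from the trace function of a simple perverse sheaf. Geometrically, this sheaf is a direct summand of the pullback of a Radon transform, which controls its singular support and the dimensions of its stalks.

The stalk cohomology that could cause large values then splits into pieces indexed by good rational approximations to the point. Away from the cusp, Frobenius fixes none of these pieces.
\end{abstract}

\tableofcontents

\section{Introduction}

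The sup-norm problem asks how large an $L^2$-normalized automorphic form can be at a single point. For a Hecke--Maass cusp form of Laplace eigenvalue $\lambda$ on the modular surface, local analysis gives the bound $O(\lambda^{1/4})$ on compact sets. Iwaniec and Sarnak \cite{IS} lowered the exponent to $5/24+\ep$, and their conjecture is that any $\ep>0$ will do. One has to restrict to compact sets, because the form reaches size $\lambda^{1/12-\ep}$ high in the cusp \cite{Sar}.

The non-archimedean counterpart of a large eigenvalue is a large conductor at one fixed place. For newforms over $\mathbb Q$ in this aspect, Saha \cite{Sah} obtained the exponent $1/4$, and Hu and Saha \cite{HS} obtained $5/24$ on compact surfaces. Over $\F_q(t)$, Sawin \cite{Saw1} introduced a geometric method and applied it to newforms of squarefree level, where it halves the local exponent as $q\to\infty$. His sup-norm theorem concerns tame ramification only. The analogue of the eigenvalue aspect involves unbounded wild ramification, and it is the subject of this paper.

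Fix a power $q$ of an odd prime $p$, a non-square $\nu\in\F_q^\times$, and a square root $\delta\in\F_{q^2}$ of $\nu$. Let $F_\infty=\F_q((1/t))$, with $|t|=q$. The role of the upper half-plane is played by
\[
\HH=\{z=x+\delta y: x\in F_\infty,\ y\in F_\infty^\times\}.
\]
The group $G=\PGL_2(F_\infty)$ acts transitively on $\HH$ by fractional linear maps, and the stabilizer $K$ of $\delta$ is a compact torus. Let $\Gamma=\PGL_2(\F_q[t])$. The quotient $\Gamma\backslash\HH$ is non-compact and has finite invariant measure, which we scale to be $1$. The height
\[
\Ht(z)=\max_{\gamma\in\Gamma}|y(\gamma z)|\in\{1,q,q^2,\ldots\}
\]
is bounded on compact subsets of $\Gamma\backslash\HH$.

\begin{defn}
A \emph{Hecke--Maass cusp form} is a function $\phi$ on $\Gamma\backslash\HH=\Gamma\backslash G/K$ that generates an irreducible cuspidal automorphic representation $\pi$ of $\PGL_2$ whose component at $\infty$ is a principal series. This component is induced from a unitary character $\chi$ of $F_\infty^\times$, and we assume that the conductor exponent $m$ of $\chi$ is at least $2$. We write $\lambda=q^{2m}$ for the conductor of $\pi$, which takes the place of the eigenvalue.
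\end{defn}

We prove the following pointwise bound.

\begin{thm}\label{thm:main}
Let $\phi$ be a Hecke--Maass cusp form and let $\Ht(z)=q^h$. Then
\[
|\phi(z)|\ll_q 200^m\,(5\sqrt q)^{h}\,\|\phi\|_2 .
\]
In particular, if $\ep>0$ and $q\ge15^{1/\ep}$, then for every compact $\Omega\subset\Gamma\backslash\HH$,
\[
\sup_{z\in\Omega}|\phi(z)|\ll_{q,\Omega}\lambda^{\ep}\,\|\phi\|_2 .
\]
\end{thm}

On the whole surface we obtain the following.

\begin{thm}\label{thm:global}
Every Hecke--Maass cusp form satisfies $\|\phi\|_\infty\ll_q 450^m\lambda^{1/8}\|\phi\|_2$. If $q\equiv3\bmod4$, it also satisfies $\|\phi\|_\infty\gg_q\lambda^{1/12}(\log m)^{-3/2}\|\phi\|_2$.
\end{thm}

\begin{rem}
In both theorems $q$ is fixed and $\lambda\to\infty$. Any odd characteristic is allowed, and $q$ may be prime. The size of $q$ depends on $\ep$: we do not obtain every $\ep>0$ for a single $q$. We have not tried to optimize the constants.
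\end{rem}

\begin{rem}
The lower bound in Theorem \ref{thm:global} is the familiar Airy peak of the Whittaker function \cite{Sar,As}. We include it to show that the restriction to compact sets is needed here too. We do not close the gap between $1/12$ and $1/8$. We also do not treat supercuspidal components at $\infty$, which are the analogues of discrete series.
\end{rem}

The proof of Theorem \ref{thm:main} has two parts. In the first, we attach a simple perverse sheaf $\mc B$ over $\F_q$ to the top-degree terms of the Fourier expansion of $\phi$. These terms involve a wildly ramified Bessel function, so $\mc B$ is hard to study directly. Over $\F_{q^2}$, however, the torus $K$ splits, and a change of cusp removes the Bessel function. This exhibits $\mc B$ geometrically as a direct summand of a pullback of the Radon transform studied in \cite{Dr,Saw1}. The comparison recognizes the Fourier transform of a simple perverse sheaf from trace functions on a dense open set, a device also used in \cite{Saw3,HL}. Sawin's calculation of characteristic cycles then shows that the stalks of $\mc B$ have dimension at most exponential in $m$, and that its singular support is nilpotent, as Laumon \cite{La2} found in the unramified case.

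The second part deals with the fact that the nilpotent cone over a point can have dimension proportional to $m$. The stalk could therefore have cohomology of large weight. We show that this cohomology is a direct sum over the connected components of the projectivized cone. The components correspond to very good approximations to $x+\delta y$ or $x-\delta y$ by rational functions over $\overline{\F}_q$. Frobenius exchanges $x+\delta y$ and $x-\delta y$, so it can fix a component only if $z$ is near the cusp. The other components contribute nothing to the trace.

\section{Preliminaries}

The first subsection sets up Fourier expansions and computes the $L^2$-norm. The second recalls what we need about singular support and the Radon transform. The last two prove general statements about stalks of perverse sheaves, one on Frobenius traces and one on dimensions.

\subsection{Notation and Fourier expansions}\label{sec:notation}

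We use the following notation throughout.
\begin{enumerate}
\item $k=\overline{\F}_q$. We fix a prime $\ell\ne p$ and an isomorphism $\Ql\cong\mathbb C$.
\item $\varpi=1/t$, $\OO=\F_q[[\varpi]]$, and $\OO_k=k[[\varpi]]$. On $k((\varpi))$ we put $|x|=q^{\deg x}$. Haar measure on $F_\infty$ gives $\OO$ mass $1$.
\item $\res(x)$ is the coefficient of $\varpi$ in $x$. We put $e(x)=\psi(\res x)$ for a fixed non-trivial character $\psi$ of $\F_q$. Thus $e$ is trivial on $\F_q[t]$ and on $\varpi^2\OO$.
\item $g(x,y)=\left(\begin{smallmatrix}y&x\\0&1\end{smallmatrix}\right)$, so that $g(x,y)\delta=x+\delta y$.
\item $P_d$ is the space of polynomials of degree at most $d$. Its projectivization $\PP^d$ is the space of effective divisors of degree $d$ on $\PP^1$. An element $x\in k((\varpi))$ defines the linear form $f\mapsto\res(fx)$ on $P_d$.
\item $t_{\mc F}$ is the trace function of a complex $\mc F$, and $\eu(V,\mc F)$ is its compactly supported Euler characteristic on $V_k$.
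\end{enumerate}
Every orbit of $\Gamma$ on $\HH$ contains a point with $|x|<1\le|y|$. We call such a point \emph{reduced}. Its height is $|y|$.

Fix a Hecke--Maass cusp form $\phi$. By the Langlands correspondence for $\mathrm{GL}_2$ (due to Deligne and Drinfeld; see \cite{Laf}), $\pi$ corresponds to an irreducible lisse sheaf $E$ of rank two on $\A^1_{\F_q}$. It is pure of weight zero, has trivial determinant, and has local representation $\chi\oplus\chi^{-1}$ at $\infty$. Since $p$ is odd and $m\ge2$, the character $\chi^2$ is ramified. Hence $E$ is not induced from $\F_{q^2}(t)$, and so it is geometrically irreducible.

Extend $E$ by zero to $\PP^1$; this is also its middle extension. Let $E^{(d)}$ be the $S_d$-invariant part of the pushforward of $E^{\boxtimes d}$ to $\PP^d$. Then $E^{(d)}[d]$ is pure, perverse and geometrically simple. Its trace function vanishes on divisors containing $\infty$. At a polynomial $f$ of degree $d$ it equals the normalized Hecke eigenvalue $c(f)$, and $|c(f)|\le2^d$.

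Put $\mu=\chi|\cdot|^{1/2}$. We realize $\pi_\infty$ on locally constant functions $\xi$ of non-zero row vectors $v=(v_1,v_2)$ satisfying $\xi(av)=\mu(a)^{-2}\xi(v)$, with the action $(g\xi)(v)=\mu(\det g)\xi(vg)$. There is a $G$-equivariant map $\xi\mapsto\phi_\xi$ to functions on $\Gamma\backslash G$, with Whittaker expansion
\begin{equation}\label{eq:fourier}
\phi_\xi(g(x,y))=\sum_{0\ne f\in\F_q[t]}c(f)\,|f|^{-1/2}\,W_\xi(fy)\,e(fx).
\end{equation}
Here
\[
W_\xi(u)=\overline\chi(\varpi^{m-2}u)\,|u|^{1/2}\,\widehat\xi(u),\qquad
\widehat\xi(u)=\int_{F_\infty}\xi(1,w)e(-uw)\,dw,
\]
and the Jacquet integral $\widehat\xi(u)$ is taken over a sufficiently large ball. We need two vectors:
\[
\xi_0(v)=\begin{cases}\mu(v_1v_2)^{-1}&\text{if }|v_1|=|v_2|,\\0&\text{otherwise,}\end{cases}
\qquad
\xi_\nu(v)=\begin{cases}\mu(v_2^2-\nu v_1^2)^{-1}&\text{if }|v_2^2-\nu v_1^2|=\max_i|v_i|^2,\\0&\text{otherwise.}\end{cases}
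\]
Over $\F_q$ the condition in the definition of $\xi_\nu$ always holds, and $\xi_\nu$ is $K$-invariant. It spans the $K$-invariant vectors, because $K$ is transitive on $\PP^1(F_\infty)$. After scaling, we may therefore assume that $\phi(x+\delta y)=\phi_{\xi_\nu}(g(x,y))$.

For a unit $u$ of $\OO/\varpi^m$, define
\[
J(u)=q^{-m/2}\,\overline\chi(u)\sum_{w\in\OO/\varpi^m}\overline\chi(w^2-\nu)\,e(-\varpi^{2-m}uw),
\qquad
\tau(\chi)=\sum_{w\in\OO/\varpi^m}\overline\chi(w)\,e(-\varpi^{2-m}w).
\]
In both sums, $\overline\chi$ is taken to be zero on non-units.

\begin{lem}\label{lem:whittaker}
The vectors $\xi_0$ and $\xi_\nu$ are fixed by $1+\varpi^mM_2(\OO)$. The function $W_{\xi_\nu}$ is supported on $|u|\le q^{m-2}$, and $W_{\xi_0}$ is supported on $|u|=q^{m-2}$. For $u\in\OO^\times$,
\[
W_{\xi_\nu}(\varpi^{2-m}u)=q^{-1}J(u),\qquad W_{\xi_0}(\varpi^{2-m}u)=q^{-1-m/2}\tau(\chi).
\]
\end{lem}

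\begin{proof}
The invariance is immediate from the definitions. For either vector, it shows that $\xi(1,w)$ is unchanged when $w$ moves by at most $q^{-m}\max(1,|w|)$. Hence $\widehat\xi(u)=0$ for $|u|>q^{m-2}$, and only $w\in\OO$ contributes when $|u|=q^{m-2}$. This gives both formulas. Finally, $\widehat{\xi_0}(u)=\int_{\OO^\times}\overline\chi(w)e(-uw)\,dw$ vanishes for $|u|<q^{m-2}$, because $\chi$ is non-trivial on $1+\varpi^{m-1}\OO$.
\end{proof}

\begin{rem}\label{rem:basechange}
Since $E$ is geometrically irreducible, it corresponds to a cuspidal representation over every $\F_{q^r}(t)$. Thus (\ref{eq:fourier}) and Lemma \ref{lem:whittaker} hold over $\F_{q^r}$, with $q$ replaced by $q^r$, with $\chi$ and $\psi$ composed with the norm and the trace, and with the same $\nu$. For even $r$, the support condition in $\xi_\nu$ is no longer vacuous.
\end{rem}

\begin{lem}\label{lem:norm}
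With this scaling, $(\log m)^{-3}\ll_q\|\phi\|_2^2\ll_q(\log m)^3$.
\end{lem}

\begin{proof}
Integrate $|\phi|^2$ against the Eisenstein series formed from $|y|^s$, whose residue at $s=1$ is a constant depending only on $q$. Up to another such constant, the integral unfolds to
\[
\sum_{f\text{ monic}}\frac{|c(f)|^2}{|f|^s}\int|\widehat{\xi_\nu}(u)|^2|u|^{s-1}du
=\frac{1-q^{1-2s}}{1-q^{1-s}}\,L(s)\int|\widehat{\xi_\nu}(u)|^2|u|^{s-1}du,
\]
where $L(s)$ is the $L$-function of the rank three sheaf $\Ad E$ on $\A^1$. We have $|\xi_\nu(1,w)|=\max(1,|w|)^{-1}$. By Plancherel's formula, the integral at $s=1$ depends only on $q$. So $\|\phi\|_2^2$ is a constant multiple of $L(1)$.

Write $\log L(1)=\sum_{n\ge1}a_nq^{-n}/n$, where $a_n$ is the sum of the trace function of $\Ad E$ over $\F_{q^n}$. Trivially $|a_n|\le3q^n$. The sheaf $\Ad E$ has no geometric coinvariants and has Swan conductor $2m-2$, so Deligne's theorem \cite{De1} gives $|a_n|\le2mq^{n/2}$. Using the first bound for $n\le2\log_q m$ and the second for larger $n$, we get $|\log L(1)|\le3\log\log m+O(1)$.
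\end{proof}

\subsection{Singular support and the Radon transform}

Call a perverse sheaf $\mc F$ on a smooth $N$-dimensional variety over $\F_q$ \emph{normalized} if it is pure of weight $N$. The Frobenius eigenvalues on $\mc H^{i-N}(\mc F)$ at a rational point then have absolute value at most $q^{i/2}$.

We twist the Fourier transform on a vector bundle of rank $n$ so that it acts on trace functions as $\pm q^{-n/2}$ times the finite Fourier transform. It preserves normalized perverse sheaves and geometric simplicity \cite{La1,KW}. We also use two other standard facts. A pure complex is geometrically a direct sum of shifted simple perverse sheaves \cite{BBD}. Complexes with the same trace functions over all finite extensions have the same class in the Grothendieck group \cite[1.1.2]{La1}.

A complex $\mc F$ on a smooth variety $V$ has a singular support $SS(\mc F)\subset T^*V$, a closed cone of dimension $\dim V$ \cite{Be}. It also has a characteristic cycle $CC(\mc F)$ \cite{Sai}. See \cite{UYZ,Ba} for the passage to $\Ql$-coefficients. A morphism $\rho\colon W\to V$ of smooth varieties is \emph{transversal} to $\mc F$ if no non-zero covector in $SS(\mc F)$ pulls back to zero. We need the following results from these papers.
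\begin{enumerate}
\item[(S1)] The singular support of a direct summand of $\mc F$ lies in $SS(\mc F)$. If $\mc F$ is perverse, then $SS(\mc F)$ is the support of $CC(\mc F)$.
\item[(S2)] If $\rho$ is transversal to $\mc F$, then every covector in $SS(\rho^*\mc F)$ is the pullback of one in $SS(\mc F)$. Moreover, the natural map $\rho^*\mc F\otimes\rho^!\Ql\to\rho^!\mc F$ is an isomorphism \cite[\S2]{Be}, \cite[\S8]{Sai}.
\item[(S3)] If $V$ is a projective space and $\Lambda$ is a general linear subspace of given dimension, then $\eu(\Lambda,\mc F)$ depends only on $CC(\mc F)$. This follows from the pullback and index formulas \cite[\S7]{Sai}.
\end{enumerate}

Let $\PP$ be a projective space of dimension $N$, let $\check\PP$ be its dual, and let $I\subset\PP\times\check\PP$ be the incidence variety, with projections $p_1$ and $p_2$. The Radon transform is $\Rad\mc F=Rp_{2*}p_1^*\mc F[N-1]$. It preserves purity and commutes with duality up to a twist. The variety $I$ is the projectivized cotangent bundle of both $\PP$ and $\check\PP$.
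\begin{enumerate}
\item[(S4)] The projectivizations of $SS(\mc F)$ and $SS(\Rad\mc F)$ are the same subset of $I$ \cite[\S3]{Be}.
\end{enumerate}

The next lemma is a case of Radon inversion \cite[Chapter IV]{KW}.

\begin{lem}\label{lem:radon}
Suppose $\mc F$ is perverse and $R\Gamma(\PP_k,\mc F)=0$. Then $\Rad\mc F$ has the same two properties. If $H_z\subset\check\PP$ is the hyperplane dual to $z\in\PP$, then
\[
\mc F_z(1-N)\cong R\Gamma(H_{z,k},\Rad\mc F)[N-1].
\]
\end{lem}

\begin{proof}
Since $\mc F$ has no cohomology, $\Rad\mc F$ is the compactly supported pushforward of $\mc F[N]$ from the complement of $I$. This complement is affine over $\check\PP$, so $\Rad\mc F\in{}^pD^{\ge0}$ by Artin vanishing. Duality gives the opposite inequality. The cohomology of $\Rad\mc F$ vanishes because $p_1$ is a projective bundle.

The map $p_2^{-1}(H_z)\to\PP$ has fibres $\PP^{N-2}$, except over $z$, where the fibre is $\PP^{N-1}$. The pushforward of $\Ql$ is therefore built from constant sheaves and the skyscraper $\Ql(1-N)[2-2N]$ at $z$. Tensoring with $\mc F$ and taking cohomology gives the formula.
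\end{proof}

\subsection{Vanishing of Frobenius traces on stalks}

Let $\mc L$ denote the quadratic Kummer sheaf on $\mathbb G_m$.

\begin{prop}\label{prop:trace}
Let $\mc F$ be a perverse sheaf on an affine open subset $X\subset\A^N_{\F_q}$, let $z\in X(\F_q)$, and let $n\ge0$. Suppose the projectivization of the fibre $SS(\mc F)_z$ lies in a finite disjoint union of closed subsets $Z_\alpha\subset\PP(T_z^*X)_k$ that are permuted by Frobenius. Suppose also that every $Z_\alpha$ fixed by Frobenius has dimension at most $n$. Then Frobenius has trace zero on $\mc H^{i-N}(\mc F)_z$ for all $i\ge n+2$.
\end{prop}

\begin{proof}
Replace $(X,\mc F,z)$ by $(X\times\mathbb G_m,\mc F\boxtimes\mc L[1],(z,1))$ and $N$ by $N+1$. This changes neither the hypothesis nor the conclusion. The extension of $\mc F$ by zero to $\PP=\PP^N$ is perverse, since $X$ is affine, and it now has no cohomology.

Put $\mc Q=\Rad\mc F$ and let $\iota\colon H_z\to\check\PP$ be the inclusion. Note that $H_z=\PP(T_z^*X)$. Define a complex $\mc C$ over $\F_q$ by the triangle
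\[
\iota^*\mc Q(-1)[-2]\longrightarrow\iota^!\mc Q\longrightarrow\mc C .
\]
By (S4), the map $\iota$ is transversal to $\mc Q$ outside $\bigcup Z_\alpha$. By (S2), the complex $\mc C$ is therefore supported on this union. Since $\iota^*\mc Q\in{}^pD^{\le0}$ and $\iota^!\mc Q\in{}^pD^{\le1}$, we have $\mc C\in{}^pD^{\le1}$. Hence $H^i(Z_\alpha,\mc C)=0$ for $i\ge\dim Z_\alpha+2$.

By Lemma \ref{lem:radon} and Artin vanishing,
\[
H^i(H_{z,k},\iota^!\mc Q)=H^{i-1}((\check\PP\setminus H_z)_k,\mc Q)=0\qquad(i\ge2).
\]
So for $i\ge2$ there are Frobenius-equivariant isomorphisms
\[
\mc H^{i-N}(\mc F)_z(-N)\cong H^{i-1}(H_{z,k},\iota^*\mc Q)(-1)\cong\bigoplus_\alpha H^i(Z_\alpha,\mc C).
\]
Frobenius permutes the summands, and for $i\ge n+2$ the summands indexed by fixed $Z_\alpha$ vanish.
\end{proof}

\subsection{Bounds for stalks in terms of Euler characteristics}

The following is a global form of the bounds of Massey and Sawin by polar multiplicities \cite{Saw2}. Its proof uses a semicontinuity argument of the kind employed by Wan and Zhang \cite{WZ}.

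\begin{prop}\label{prop:stalk}
Let $\mc F$ be a perverse sheaf on $\PP^N_k$. Let $\eu_j$ be its Euler characteristic on a general linear subspace of dimension $j$, with $\eu_j=0$ for $j<0$. Then for every point $x$ and every $0\le j\le N$,
\[
\dim\mc H^{j-N}(\mc F)_x\le|\eu_j-2\eu_{j-1}+\eu_{j-2}| .
\]
\end{prop}

\begin{proof}
Let $S$ be the smooth irreducible variety of triples $(\Lambda,l_1,l_2)$, where $\Lambda$ is a linear subspace of dimension $j$ and $l_1,l_2$ are linear forms. For such a triple, let $U=\Lambda\setminus\{l_1l_2=0\}$, and let $\mc L'$ be the pullback of $\mc L$ to $U$ by $l_1/l_2$.

First fix $\Lambda$ and a complex $\mc M$ on it. As $l_1$ and $l_2$ vary, $\mc M\otimes\mc L'$ is locally an external product of $\mc M$ with two copies of $\mc L$. Its $!$-extension and $*$-extension across $l_1l_2=0$ therefore agree. By generic base change \cite{De2}, we get $H^*_c(U,\mc M\otimes\mc L')=H^*(U,\mc M\otimes\mc L')$ for general $l_1,l_2$. By Artin vanishing, these groups vanish in positive degrees if $\mc M\in{}^pD^{\le0}$, and in all non-zero degrees if $\mc M$ is perverse.

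Now consider the spaces $H^{j-N}_c(U,\mc F\otimes\mc L')$ as the triple varies. The universal $U$ is smooth over $\PP^N$ and affine over $S$. These spaces are thus the stalks of $\mc H^{-\dim S}$ of a complex in ${}^pD^{\ge0}(S)$. Such a sheaf has no non-zero local sections with nowhere dense support, so its stalks have dimension at most its generic rank.

For a general triple, $\mc F|_\Lambda[j-N]$ is perverse, so the generic rank is $|\eu(U,\mc F\otimes\mc L')|$. Twisting by a character of order prime to $p$ does not change Euler characteristics \cite{Il}. Hence, for every triple,
\[
\dim H^{j-N}_c(U,\mc F\otimes\mc L')\le|\eu_j-2\eu_{j-1}+\eu_{j-2}| .
\]

Finally, take $\Lambda$ general among the subspaces through $x$, and let $\mc M$ be the extension by zero of $\mc F|_{\Lambda\setminus\{x\}}[j-N]$. Counting dimensions of supports shows that $\mc M\in{}^pD^{\le0}$. For general $l_1,l_2$ we then have $x\in U$ and $H^1_c(U,\mc M\otimes\mc L')=0$. By excision, $H^{j-N}_c(U,\mc F\otimes\mc L')$ surjects onto $\mc H^{j-N}(\mc F)_x$.
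\end{proof}

\section{The Radon transform of a symmetric power}

Fix $D>2m-4$. The space $H^1(\PP^1_k,E)$ has dimension $2m-4$, and the cohomology of $E^{(D)}$ is its $D$th exterior power, which vanishes. By Lemma \ref{lem:radon},
\[
\mc R_D=\Rad(E^{(D)}[D])
\]
is a pure perverse sheaf on $\check\PP^D$. Suppose $x$ defines a non-zero linear form on $P_D$. Summing over the leading coefficient of $f$, and using the vanishing of the cohomology, we find
\begin{equation}\label{eq:radontrace}
\sum_{\deg f=D}c(f)e(fx)=q\sum_{\substack{f\text{ monic},\ \deg f=D\\\res(fx)=0}}c(f)=-q\,t_{\mc R_D}([x]).
\end{equation}
The same holds over every finite extension.

We next state the case of Sawin's theorem on characteristic cycles that we need. For integers $w_0,w_1,w_2\ge0$ with $w_0+w_1+2w_2=D$, define a closed cone $\Sigma_{w_0,w_1,w_2}\subset T^*\PP^D$ of dimension $D$ as follows. Its base points are the divisors $w_0\infty+D_1+2D_2$, with $D_i$ effective of degree $w_i$. Its covectors at such a point are the linear forms on $P_D=H^0(\PP^1,\OO(D))$ that kill every section vanishing on $w_0\infty+D_2$.

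\begin{thm}[{Sawin \cite[\S2]{Saw1}}]\label{thm:sawin}
Let $\mc M$ be a perverse sheaf on $\PP^1$ that is lisse of rank two on $\A^1$. Suppose the cotangent fibre at $\infty$ has multiplicity $2m$ in $CC(\mc M)$. Then the sign-isotypic part of the pushforward of $\mc M^{\boxtimes D}$ to $\PP^D$ has characteristic cycle
\[
\sum_{w_0+w_1+2w_2=D}\binom{2m}{w_0}2^{w_1}\,[\Sigma_{w_0,w_1,w_2}].
\]
\end{thm}

No tameness is assumed in this theorem. It applies to $\mc M=E[1]$, whose Artin conductor at $\infty$ is $2m$. For this sheaf the sign-isotypic part is $E^{(D)}[D]$.

\begin{lem}\label{lem:ssradon}
Every non-zero covector of $SS(\mc R_D)$ at $[x]$ has the form $\res(CB^2\,dx)$, for some $A,B,C\in k[t]$ and $w_1,w_2\ge0$ with $BC\neq0$ and
\[
D-2m\le w_1+2w_2\le D,\quad \deg C\le w_1,\quad\deg B\le w_2,\quad\deg(A-xB)\le-w_1-w_2-2 .
\]
\end{lem}

\begin{proof}
A covector at $[x]$ is $\res(f\,dx)$ for some $f\in P_D$. By (S4), (S1) and Theorem \ref{thm:sawin}, the pair $(f,x)$ lies in some $\Sigma_{w_0,w_1,w_2}$ with $w_0\le2m$. Let $C$ and $B$ be equations for $D_1$ and $D_2$ on $\A^1$, scaled so that $f=CB^2$. Then $\res(xBv)=0$ for all $v\in P_{w_1+w_2}$. Take $A$ to be the polynomial part of $xB$.
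\end{proof}

\begin{lem}\label{lem:betti}
The total dimension of the stalk cohomology of $\mc R_D$ at any point is at most
\[
S_D=8(D+1)^2\,5^D(6/5)^{2m}.
\]
\end{lem}

\begin{proof}
Let $\Lambda\subset\PP^D$ be a general linear subspace of codimension $j+1$, and let $\Lambda^\perp\subset\check\PP^D$ be the $j$-dimensional space of hyperplanes containing it. Those hyperplanes that also contain a given point form a $\PP^j$ if the point lies in $\Lambda$, and a $\PP^{j-1}$ otherwise. Since $\eu(\PP^D,E^{(D)})=0$, we get $\eu(\Lambda^\perp,\mc R_D)=\pm\eu(\Lambda,E^{(D)})$. By Proposition \ref{prop:stalk}, it is enough to show that
\begin{equation}\label{eq:euler}
|\eu(\Lambda,E^{(D)})|\le2(D+1)\,5^D(6/5)^{2m}.
\end{equation}

By Theorem \ref{thm:sawin} and (S3), we may replace $E[1]$ by the sum of $\Ql^2[1]$ and a skyscraper of dimension $2m$ at $\infty$. This replaces $E^{(D)}[D]$ by the sum, over $a+b+w_0=D$, of $\binom{2m}{w_0}$ copies of the pushforward of $\Ql[a+b]$ along
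\[
\PP^a\times\PP^b\to\PP^D,\qquad(D',D'')\mapsto w_0\infty+D'+D''.
\]
The image of the differential of this map consists of the sections vanishing on $w_0\infty+\gcd(D',D'')$. The covectors that kill it therefore lie in the cones $\Sigma$. These cones have dimension $D$, so a general $\Lambda$ has no non-zero conormal vector in them.

The preimage of $\Lambda$ is thus a smooth intersection of $j+1$ hypersurfaces of bidegree $(1,1)$. Its Euler characteristic is the coefficient of $u^av^b$ in
\[
(1+u)^{a+1}(1+v)^{b+1}\left(\frac{u+v}{1+u+v}\right)^{j+1}.
\]
Cauchy's estimate on $|u|=|v|=1/4$ bounds this by $2\cdot5^{a+b}$. Summing over $a$, $b$ and $w_0$ gives (\ref{eq:euler}).
\end{proof}

\section{Relationship between Maass forms and Radon transforms}\label{sec:relation}

Throughout this section, fix $s\ge0$ and put
\[
b=m+s,\qquad d=b-2,\qquad D=3m+s-2 .
\]
We study $\phi$ on the set $|y|=q^{-s}$. Let $X$ be the variety over $\F_q$ of pairs
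\[
x=x_1\varpi+\cdots+x_{b-1}\varpi^{b-1},\qquad y=y_s\varpi^s+\cdots+y_{b-1}\varpi^{b-1},\qquad y_s\ne0,
\]
and let $Y$ be the variety of such $y$. The pairing $\res(fx)$ makes $X\to Y$ the dual bundle of $P_d\times Y$. Let $U\subset P_d\times Y$ be the open set where $\deg f=d$.

By Lemma \ref{lem:whittaker}, for $|y|=q^{-s}$ we have
\begin{equation}\label{eq:top}
\phi_{\xi_\nu}(g(x,y))=q^{-1-d/2}\sum_{\deg f=d}c(f)J(\varpi^{m-2}fy)e(fx)+\sum_{\deg f<d}(\cdots)\,e(fx),
\end{equation}
where the omitted coefficients do not depend on $x$. By Remark \ref{rem:basechange}, the same holds over every $\F_{q^r}$.

\subsection{A sheaf for the top Fourier coefficients}

\begin{lem}\label{lem:G}
There is a normalized, geometrically simple perverse sheaf $\mc G$ on $P_d\times Y$ over $\F_q$ whose restriction to $U$ is non-zero and has trace function $\pm c(f)J(\varpi^{m-2}fy)$ over every $\F_{q^r}$. The sign does not depend on $r$.
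\end{lem}

\begin{proof}
View $\OO/\varpi^m$ as the affine space $\A^m$, and let $\mathbb U\subset\A^m$ be its unit group. The Lang isogeny gives a rank one sheaf $\mc L_{\overline\chi}$ on $\mathbb U$ with trace function $\overline\chi$. Its derived pushforward to $\A^m$ is $(\mathbb U,\mc L_{\overline\chi})$-equivariant. Every non-unit is fixed by the subgroup $1+\varpi^{m-1}\mathbb G_a$, on which $\mc L_{\overline\chi}$ is geometrically non-trivial. So the pushforward vanishes outside $\mathbb U$.

The map $w\mapsto w^2-\nu$ is \'etale wherever $w^2-\nu$ is not a unit. Hence $\overline\chi(w^2-\nu)$, extended by zero, is up to sign the trace function of a normalized, geometrically simple perverse sheaf on $\A^m$. This function is not invariant under translation by $\varpi^{m-1}\OO$, so its Fourier transform does not vanish on $\mathbb U$. Taking the Fourier transform, restricting to $\mathbb U$ and twisting by $\mc L_{\overline\chi}$, we obtain a normalized, geometrically simple perverse sheaf $\mc J$ with trace function $\pm J$.

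The map $(f,y)\mapsto(f,\varpi^{m-2}fy)$ identifies $U$ with $\{\deg f=d\}\times\mathbb U$. Let $\mc G$ be the intermediate extension of $E^{(d)}[d+1]\boxtimes\mc J$ from $U$.
\end{proof}

Let $\mc B$ be the Fourier transform of $\mc G$ relative to $Y$. It is a normalized, geometrically simple perverse sheaf on $X$, defined over $\F_q$. By (\ref{eq:top}),
\begin{equation}\label{eq:phiB}
\phi(x+\delta y)=\pm q^{-1/2}\,t_{\mc B}(x,y)+\sum_{\deg f<d}(\cdots)\,e(fx).
\end{equation}
The last sum may include $f=0$. We will not need to know its coefficients.

\subsection{A change of cusp}

We now work over $\F_{q^2}$. Put $z_\pm=x\pm\delta y$ and
\[
\sigma=\begin{pmatrix}\delta&-\delta\\1&1\end{pmatrix},\qquad
M=g(x,y)\sigma=\begin{pmatrix}z_+&z_-\\1&1\end{pmatrix}.
\]
For $(x,y)\in X$, the polynomial $a=t^bz_++1$ has constant term $1$. Let $a'$ be its inverse modulo $t^b$, of degree less than $b$. Define
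\[
\gamma=\begin{pmatrix}a'&(1-aa')/t^b\\-t^b&a\end{pmatrix},\qquad
\kappa=1+\frac{\varpi^b}{2\delta y}\begin{pmatrix}1&0\\-1&0\end{pmatrix},\qquad
\zeta=1+2\delta t^by .
\]
Then $\gamma$ is a polynomial matrix of determinant $1$, and $\kappa\equiv1\bmod\varpi^m$. Multiplying $M$ on the right by $\kappa$ replaces $z_+$ by $a/t^b$. It follows that
\begin{equation}\label{eq:matrix}
\gamma M\kappa=\zeta\,g(x',y'),\qquad y'=\frac1{t^b\zeta},\qquad x'=y'-\frac{a'}{t^b}.
\end{equation}
The coefficients of all these Laurent series are regular functions on $X$. We have $\deg y'=-b-m=m-2-D$, and the coefficient of $\varpi^b$ in $x'$ is $-1$. So $x'$ defines a non-zero linear form on $P_D$, and we obtain a morphism
\[
\rho\colon X_{\F_{q^2}}\to\check\PP^D,\qquad(x,y)\mapsto[x'].
\]

\begin{lem}\label{lem:voronoi}
For even $r$ and $(x,y)\in X(\F_{q^r})$, the form $\phi_{\xi_\nu}$ over $\F_{q^r}(t)$ satisfies
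\[
\phi_{\xi_\nu}(g(x,y))=-\overline\chi(2\delta)\,\tau(\chi)\,q^{-r(m+D)/2}\;t_{\rho^*\mc R_D}(x,y),
\]
where $\chi$ and $\tau(\chi)$ are also taken over $\F_{q^r}$.
\end{lem}

\begin{proof}
We have $v\sigma=(v_2+\delta v_1,v_2-\delta v_1)$ and $\det\sigma=2\delta$, so $\xi_\nu=\overline\chi(2\delta)\,\sigma\xi_0$. The function $\phi_{\xi_0}$ is invariant under $\gamma$ on the left, under $\kappa$ on the right, and under scalars. By (\ref{eq:matrix}),
\[
\phi_{\xi_\nu}(g(x,y))=\overline\chi(2\delta)\,\phi_{\xi_0}(M)=\overline\chi(2\delta)\,\phi_{\xi_0}(g(x',y')).
\]
By Lemma \ref{lem:whittaker}, only polynomials of degree $D$ occur in the expansion (\ref{eq:fourier}) of the last term, and $W_{\xi_0}(fy')$ is the same for all of them. Now apply (\ref{eq:radontrace}).
\end{proof}

\subsection{Nilpotent covectors}

Let $\mathfrak m$ be the space of $2\times2$ matrices with diagonal entries in $\varpi^2\OO_k$ and off-diagonal entries in $\varpi^{2-m}\OO_k$. It is stable under conjugation by $1+\varpi^mM_2(\OO_k)$. It is also orthogonal to $\varpi^mM_2(\OO_k)$ under the pairing $\res\tr$.

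For $(x,y)\in X(k)$, write $g=g(x,y)$ and put
\[
V_{x,y}=\{\theta\in\mathfrak{sl}_2(k[t]):M^{-1}\theta M\in\mathfrak m\},\qquad
\omega_\theta=\res\tr(\theta\,dg\,g^{-1})\in T^*_{(x,y)}X .
\]

\begin{lem}\label{lem:injective}
The linear map $\theta\mapsto\omega_\theta$ is injective on $V_{x,y}$.
\end{lem}

\begin{proof}
Put $\eta=g^{-1}\theta g\in\sigma\mathfrak m\sigma^{-1}$. Then $\omega_\theta=\res(\eta_{11}\,dy/y+\eta_{21}\,dx/y)$. Modulo $\varpi^m$, the quantity $dy/y$ ranges over $\OO_k$, and $dx/y$ ranges over $\varpi^{1-s}\OO_k$. If $\omega_\theta=0$, it follows that $\eta_{11}\in\varpi^2\OO_k$ and $\eta_{21}\in\varpi^{s+1}\OO_k$.

The polynomial $\theta_{21}=\eta_{21}/y$ then has negative degree, so it vanishes. Next $\theta_{11}=\eta_{11}$ vanishes for the same reason. Now the only entry of $\eta$ that can be non-zero is $\eta_{12}=\theta_{12}/y$, and the diagonal entries of $\sigma^{-1}\eta\sigma$ are $\pm\eta_{12}/(2\delta)$. These lie in $\varpi^2\OO_k$, so $\theta_{12}=0$.
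\end{proof}

\begin{lem}\label{lem:nilpotent}
Every non-zero covector of $SS(\mc R_D)$ at $\rho(x,y)$ pulls back to $\omega_\theta$ for some non-zero nilpotent $\theta\in V_{x,y}$. In particular, $\rho$ is transversal to $\mc R_D$.
\end{lem}

\begin{proof}
Write the covector as $\res(CB^2dx')$ as in Lemma \ref{lem:ssradon}. Put $R=A-x'B$, $g'=g(x',y')$, and
\[
\theta'=C\begin{pmatrix}AB&-A^2\\B^2&-AB\end{pmatrix},\qquad\text{so that}\qquad
g'^{-1}\theta'g'=C\begin{pmatrix}BR&-R^2/y'\\B^2y'&-BR\end{pmatrix}.
\]
The inequalities of Lemma \ref{lem:ssradon}, together with $\deg y'=m-2-D$, give $\deg(CBR)\le-2$ and $\deg(CB^2y')\le m-2$. They also give
\[
\deg(CR^2/y')\le-(w_1+2w_2)-4-(m-2-D)\le m-2 .
\]
So $g'^{-1}\theta'g'\in\mathfrak m$. Since $dy'/y'\in\OO_k$, we get
\[
\res\tr(\theta'\,dg'\,g'^{-1})=\res(CBR\,dy'/y'+CB^2\,dx')=\res(CB^2\,dx').
\]

Put $\theta=\gamma^{-1}\theta'\gamma$. By (\ref{eq:matrix}), $M^{-1}\theta M=\kappa g'^{-1}\theta'g'\kappa^{-1}\in\mathfrak m$. So $\theta$ is a non-zero nilpotent element of $V_{x,y}$. Differentiating $g'=\zeta^{-1}\gamma g\sigma\kappa$ and using $\tr\theta'=0$, we find
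\[
\tr(\theta'\,dg'\,g'^{-1})=\tr(\theta'\,d\gamma\,\gamma^{-1})+\tr(\theta\,dg\,g^{-1})+\tr(g'^{-1}\theta'g'\,\kappa^{-1}d\kappa).
\]
The first term on the right is a polynomial in $t$, and the third lies in $\varpi^2\OO_k$. Both have residue zero, so the covector pulls back to $\omega_\theta$. This is non-zero by Lemma \ref{lem:injective}.
\end{proof}

\subsection{Comparing the two sheaves}

\begin{prop}\label{prop:compare}
Over $k$, a shift of $\mc B$ is a direct summand of $\rho^*\mc R_D$. Consequently, at every point $(x,y)\in X(k)$:
\begin{enumerate}
\item the stalk cohomology of $\mc B$ has total dimension at most $S_D$;
\item every covector of $SS(\mc B)$ equals $\omega_\theta$ for some nilpotent $\theta\in V_{x,y}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\mc A=\rho^*\mc R_D$. By Lemma \ref{lem:nilpotent} and (S2), it is isomorphic to $\rho^!\mc R_D(j)[2j]$, where $j=D-\dim X$. The functor $\rho^*$ does not raise weights and $\rho^!$ does not lower them, so $\mc A$ is pure. Hence $\mc A$ is geometrically a direct sum of shifted simple perverse sheaves, and so is its inverse Fourier transform $\mc A'$ on $P_d\times Y$.

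Compare the coefficients of $e(fx)$ with $\deg f=d$ in (\ref{eq:top}) and in Lemma \ref{lem:voronoi}. On $U(\F_{q^r})$, for every even $r$, this gives $t_{\mc G}=\alpha_r\,t_{\mc A'}$. The constant $\alpha_r$ is the product of a fixed sign, the $r$th power of a fixed $\ell$-adic unit, and the Gauss sum $\tau(\chi)$ over $\F_{q^r}$. By the trace formula, $\alpha_r$ is the trace function of a complex on $\operatorname{Spec}\F_{q^2}$.

In the Grothendieck group of $U_k$, the class of the simple object $\mc G|_U$ is therefore an integer multiple of the class of $\mc A'|_U$. So $\mc G|_U$ occurs among the simple summands of $\mc A'|_U$. A simple perverse sheaf is determined by its restriction to an open set on which it is non-zero. Hence a shift of $\mc G$ is a summand of $\mc A'$, and a shift of $\mc B$ is a summand of $\mc A$.

Statement (i) now follows from Lemma \ref{lem:betti}. Statement (ii) follows from (S1), (S2) and Lemma \ref{lem:nilpotent}.
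\end{proof}

\section{Bounds on compact sets}

We keep the notation of Section \ref{sec:relation}. We first describe the nilpotent elements of $V_{x,y}$ and use Proposition \ref{prop:trace} to bound $t_{\mc B}$. We then recover $\phi$ from its top Fourier coefficients.

\begin{lem}\label{lem:cone}
Let $(x,y)\in X(\F_q)$ and $\Ht(x+\delta y)=q^h$. The nilpotent elements of $V_{x,y}$ form a finite union of linear subspaces, any two of which meet only at zero. Frobenius permutes these subspaces, and any non-zero one that it fixes has dimension at most $h-1$.
\end{lem}

\begin{proof}
A non-zero nilpotent element of $\mathfrak{sl}_2(k[t])$ can be written as
\[
\theta=C\begin{pmatrix}AB&-A^2\\B^2&-AB\end{pmatrix},
\]
with $A,B,C\in k[t]$ and $A,B$ coprime. It determines the point $[A:B]\in\PP^1(k(t))$. Put $l_\pm=Bz_\pm-A$. Then
\[
M^{-1}\theta M=\frac{C}{2\delta y}\begin{pmatrix}-l_+l_-&-l_-^2\\l_+^2&l_+l_-\end{pmatrix}.
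\]
So $\theta\in V_{x,y}$ if and only if
\begin{equation}\label{eq:approx}
|C\,l_+l_-|\le q^{-2}|y|\qquad\text{and}\qquad|C\,l_\pm^2|\le q^{m-2}|y| .
\end{equation}
For fixed $[A:B]$, this is a bound on $\deg C$, so it defines a linear subspace. Subspaces belonging to different points $[A:B]$ meet only at zero.

We claim that only finitely many $[A:B]$ occur. By symmetry, we may assume $|l_+|\ge|l_-|$. Then $|l_+|$ is bounded above by (\ref{eq:approx}). It is at least $|y|$, since $l_+-l_-=2\delta By$, and $|l_+|=1$ if $B=0$. So it takes finitely many values. If $[A:B]$ and $[A':B']$ both occur and $|l_+|=|l'_+|$, then (\ref{eq:approx}) gives
\[
|y|\,|AB'-A'B|=|l_+l'_--l'_+l_-|\le q^{-2}|y| .
\]
This forces $AB'=A'B$, which proves the claim.

Frobenius exchanges the columns of $M$, so it preserves $V_{x,y}$ and permutes the subspaces. If it fixes $[A:B]$, we may take $A,B\in\F_q[t]$. Choose $\gamma_0\in\Gamma$ with bottom row $(B,-A)$, and put $z=x+\delta y$. Then $|y|/|l_+l_-|=|y(\gamma_0z)|\le q^h$. Now (\ref{eq:approx}) gives $\deg C\le h-2$.
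\end{proof}

\begin{prop}\label{prop:boundB}
If $(x,y)\in X(\F_q)$ and $\Ht(x+\delta y)=q^h$, then $|t_{\mc B}(x,y)|\le S_D\,q^{(h+1)/2}$.
\end{prop}

\begin{proof}
The map $\theta\mapsto\omega_\theta$ is linear and injective, and it commutes with Frobenius. By Proposition \ref{prop:compare}(ii) and Lemma \ref{lem:cone}, the hypothesis of Proposition \ref{prop:trace} holds with $n=h$. Only the groups $\mc H^{i-\dim X}(\mc B)$ with $i\le h+1$ therefore contribute to the trace. Their eigenvalues have absolute value at most $q^{(h+1)/2}$, and their total dimension is at most $S_D$ by Proposition \ref{prop:compare}(i).
\end{proof}

We extend $t_{\mc B}$ to all $(x,y)\in F_\infty^2$ with $|y|=q^{-s}$, by reducing $x$ modulo $\F_q[t]+\varpi^b\OO$ and $y$ modulo $\varpi^b\OO$. Moving $x$ and $y$ by less than $|y|$ does not change the height. So (\ref{eq:phiB}) and Proposition \ref{prop:boundB} hold for all such pairs.

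For $o\in\PP^1(\F_q)$, let $\xi^o$ agree with $\xi_\nu$ on the vectors whose direction reduces to $o$ modulo $\varpi$, and vanish elsewhere. Write $\phi^o=\phi_{\xi^o}$, so that $\phi_{\xi_\nu}=\sum_o\phi^o$ on $\Gamma\backslash G$.

\begin{lem}\label{lem:piece}
If $o\ne[1:0],[0:1]$, $|y|=q^{-s}$ and $\Ht(x+\delta y)=q^h$, then $|\phi^o(g(x,y))|\le S_D\,q^{h/2}$.
\end{lem}

\begin{proof}
For $\alpha,\beta\in\F_q$, put $g_{\alpha,\beta}=g(\beta\varpi^{m-1},1+\alpha\varpi^{m-1})$. For any $o=[v_1:v_2]\in\PP^1(\F_q)$, the definition of $\xi_\nu$ gives $g_{\alpha,\beta}\,\xi^o=\psi_o(\alpha,\beta)\,\xi^o$, where
\[
\psi_o(\alpha,\beta)=\chi\left(1+\frac{\alpha(v_2^2+\nu v_1^2)-2\beta v_1v_2}{v_2^2-\nu v_1^2}\,\varpi^{m-1}\right).
\]
The $\psi_o$ are characters of $\F_q^2$. They are distinct, because the coefficients of $\alpha$ and $\beta$ determine $(v_2+\delta v_1)/(v_2-\delta v_1)$, and hence $o$. By orthogonality,
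\[
\phi^o(g(x,y))=q^{-2}\sum_{\alpha,\beta\in\F_q}\overline{\psi_o(\alpha,\beta)}\;
\phi\bigl(x+\beta\varpi^{m-1}y+\delta(1+\alpha\varpi^{m-1})y\bigr).
\]
Insert (\ref{eq:phiB}). If $\deg f<d$, then $e(f\beta\varpi^{m-1}y)=1$, so the corresponding term does not depend on $\beta$. When $v_1v_2\ne0$, the character $\psi_o$ is non-trivial in $\beta$, and all such terms cancel. Proposition \ref{prop:boundB} bounds what remains.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $z=x+\delta y$ is reduced, so $|y|=q^h$. If $h>m-2$, then $\phi(z)=0$ by Lemma \ref{lem:whittaker}. Assume $h\le m-2$, and take $s=h$.

For $\beta\in\F_q$, use the transitivity of the upper triangular group on $\HH$ to write
\[
\begin{pmatrix}0&-1\\1&\beta t^h\end{pmatrix}g(x,y)=g(x_\beta,y_\beta)\,\kappa_\beta\quad\text{in }G,\qquad\kappa_\beta\in K .
\]
The bottom row on the left is $(y,x+\beta t^h)$. Hence $|y_\beta|=q^{-h}$. Moreover, the points $[0:1]\kappa_\beta$ have distinct reductions in $\PP^1(\F_q)$ as $\beta$ varies.

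The group $K$ acts on $\PP^1(\F_q)$ through the simply transitive action of $\F_{q^2}^\times/\F_q^\times$. For any given $o$, the points $o\kappa_\beta^{-1}$ therefore take $q\ge3$ distinct values. Choose $\beta$ so that $o'=o\kappa_\beta^{-1}$ is neither $[1:0]$ nor $[0:1]$. Since $\xi_\nu$ is $K$-invariant, we have $\kappa_\beta\xi^o=\xi^{o'}$. By Lemma \ref{lem:piece},
\[
|\phi^o(g(x,y))|=|\phi^{o'}(g(x_\beta,y_\beta))|\le S_D\,q^{h/2}.
\]
Summing over $o$ and substituting $D=3m+h-2$ gives
\[
|\phi(z)|\le(q+1)\,S_D\,q^{h/2}\ll_q m^2\,180^m\,(5\sqrt q)^h .
\]
Lemma \ref{lem:norm} now gives the first claim. The second follows because $200^m\le15^{2m}\le\lambda^\ep$ when $q\ge15^{1/\ep}$.
\end{proof}

\section{Bounds in the cusp}

High in the cusp the Fourier expansion is short, and we estimate it term by term.

\begin{lem}\label{lem:cusp}
Let $z$ be reduced, with $|y|=q^h$, and suppose $d=m-2-h\ge0$. Then
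\[
|\phi(z)|\ll_q2^d\,(q^{d/2}+q^{m/4-d/2}).
\]
\end{lem}

\begin{proof}
Put $n=\lfloor m/2\rfloor$. Choose $\alpha\in F_\infty$ with $|\alpha|=q^{m-2}$ such that $\chi(1+v)=e(\alpha v)$ for all $v\in\varpi^{m-n}\OO$. Write $u=-\alpha\beta$ with $0\ne\beta\in\OO$. In the integral $\widehat{\xi_\nu}(u)$, replace $w$ by $w+v$ when $|w|\le1$, and by $w(1+v)$ when $|w|>1$. Then average over $v\in\varpi^{m-n}\OO$. Only the following $w$ survive:
\begin{enumerate}
\item those $w\in\OO$ with $\beta w^2-2w-\beta\nu\equiv0\bmod\varpi^n$;
\item those $w\notin\OO$ for which $w'=\beta w$ is a unit with $w'^2-2w'-\nu\beta^2\equiv0\bmod\varpi^n$.
\end{enumerate}
Each residue class of solutions contributes at most $q^{-n}$ in absolute value.

If $\beta$ is not a unit, each case has one class of solutions. If $\beta$ is a unit, the second case is empty, and the first reads $(\beta w-1)^2\equiv1+\nu\beta^2\bmod\varpi^n$. In all cases we obtain
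\[
|\widehat{\xi_\nu}(u)|\le2q^{j/2-n},\qquad j=\min\bigl(n,\operatorname{ord}_\varpi(1+\nu\beta^2)\bigr).
\]

As $f$ runs over $P_d(\F_q)$, the element $\beta=-fy/\alpha$ runs over a set of representatives for $\OO/\varpi^{d+1}$. A given $j\ge1$ confines $\beta$ to at most two classes modulo $\varpi^j$. Therefore (\ref{eq:fourier}) gives
\[
|\phi(z)|\ll2^d\,q^{h/2-n}\sum_{j=0}^nq^{j/2}\,(q^{d+1-j}+1)\ll_q2^d\,q^{-d/2}\,(q^d+q^{m/4}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
For $h\le m/2$, Theorem \ref{thm:main} gives $|\phi(z)|\ll_q(200\sqrt5)^mq^{m/4}\|\phi\|_2$. For $h>m/2$, Lemmas \ref{lem:cusp} and \ref{lem:norm} give $|\phi(z)|\ll_q2^mq^{m/4}\|\phi\|_2$. Since $200\sqrt5<450$ and $q^{m/4}=\lambda^{1/8}$, the upper bound follows.

Now suppose $q\equiv3\bmod4$, so that $-\nu=w_0^2$ for some $w_0\in\F_q$. Put $j=\lceil m/3\rceil$, which is less than $m$. For $w=w_0(1+v)$ we have
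\[
w^2-\nu=2w_0^2\,(1+v+v^2/2).
\]
The map $v\mapsto1+v+v^2/2$ is a homomorphism from $\varpi^j\OO$ to $(\OO/\varpi^m)^\times$. So on the ball $w_0+\varpi^j\OO$, the function $\xi_\nu(1,w)$ is a constant of absolute value $1$ times $e(u_0w)$, for some $u_0$ with $|u_0|=q^{m-2}$.

Integrate $\xi_\nu(1,w)e(-u_0w)$ over this ball, and expand the indicator function of the ball in characters of $\OO$. Recall from the proof of Lemma \ref{lem:whittaker} that only $w\in\OO$ contributes to $\widehat{\xi_\nu}(u)$ when $|u|=q^{m-2}$. We obtain
\[
\Bigl|\sum_{u\in\varpi^{2-j}\OO/\varpi^2\OO}e(uw_0)\,\widehat{\xi_\nu}(u_0+u)\Bigr|=1 .
\]
There are $q^j$ terms, so some $y=u_0+u$ has $|W_{\xi_\nu}(y)|\ge q^{(m-2)/2-j}\gg_qq^{m/6}$. Since $W_{\xi_\nu}(y)$ is a Fourier coefficient of $x\mapsto\phi(x+\delta y)$, we get $\|\phi\|_\infty\gg_q\lambda^{1/12}$. Lemma \ref{lem:norm} completes the proof.
\end{proof}

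\end{document}
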